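\documentclass[10pt,a4paper,reqno]{article}
\usepackage[margin=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\ep}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{\textbf{Almost-monotonicity at typical points:\\ De Giorgi's Willmore conjecture and the Landau--Lifshitz--Gilbert flow in all dimensions}}
\author{Claude}
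\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study scale-invariant localised energies when the Euler--Lagrange operator is controlled only in $L^2$. In high dimensions these energies are not almost monotone at every point. They are, however, almost monotone at points carrying nearly all of the energy, and this suffices for two problems previously solved only in low dimensions.

The first part concerns diffuse interfaces. In every dimension, phase fields with bounded diffuse area and Willmore energy concentrate on an integral varifold with square-integrable mean curvature. This proves the modified conjecture of De Giorgi, established by R\"oger--Sch\"atzle for $n\leqslant3$.

The second part concerns the Landau--Lifshitz--Gilbert flow on a closed manifold of any dimension $n\geqslant3$. We prove $\ep$-regularity, construct global weak solutions which are smooth off a closed set of locally finite $n$-dimensional parabolic measure, and show that topologically nontrivial data of small energy blow up in finite time. These results were known for $n\leqslant4$.
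\end{abstract}

\tableofcontents

\section*{Introduction}
\addcontentsline{toc}{section}{Introduction}

The analysis of harmonic flows of geometric structures by Fadel, Loubeau, Moreno and S\'a Earp \cite[\S2]{FLMS} follows a scheme going back to Struwe, Chen--Struwe and Chen--Ding \cite{St,CS,CD}. A scale-invariant localised energy satisfies a differential inequality whose error is integrable across scales. An integrating factor then carries smallness from one scale to all lower ones. This gives $\ep$-regularity and an energy gap, and a homotopy obstruction turns these into finite-time singularities.

We apply this scheme to two problems in which the error is produced by a force lying only in $L^2$. Above a critical dimension such an error need not be integrable, and the scheme appears to break down. Our remedy is to measure the error on each ball against the energy of that same ball. By Besicovitch's covering theorem, the centres at which this ratio is too large carry little energy. We call the other centres \emph{typical}, and show that they are enough to run the scheme. Discarding bad centres in this way is familiar in varifold theory \cite{Al,Br}.

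\bigskip

Section \ref{sec:DG} deals with the phase-field approximation of the Willmore energy. Let $\Omega\subset\R^n$ be open and bounded, $W(s):=\frac14(1-s^2)^2$ and $\sigma:=\int_{-1}^1\sqrt{2W}$. For $u\in W^{2,2}_{\rm loc}(\Omega)$, define the energy density, the discrepancy and the diffuse mean curvature by
\[
e_\ep:=\frac\ep2|\nabla u|^2+\frac{W(u)}\ep,\qquad
\xi_\ep:=\frac\ep2|\nabla u|^2-\frac{W(u)}\ep,\qquad
f_\ep:=-\ep\Delta u+\frac{W'(u)}\ep,
\]
and set
\[
\mu_\ep:=e_\ep\,dx,\qquad \cF_\ep(u):=\mu_\ep(\Omega)+\frac1\ep\int_\Omega f_\ep^2 .
\]
De Giorgi \cite{DG} conjectured in 1991 that functionals of this kind $\Gamma$-converge, at smooth sets, to area plus Willmore energy. With his original weight the curvature term disappears in the limit \cite{BFP}. The statement for $\cF_\ep$ is known as the \emph{modified conjecture of De Giorgi}.

Bellettini--Paolini \cite{BP} proved the upper bound. After partial results in \cite{BM,Mo1}, the lower bound was proved by R\"oger--Sch\"atzle \cite{RS} for $n=2,3$, and by Nagase--Tonegawa \cite{NT} for $n=2$. To the best of our knowledge the case $n\geqslant4$ has remained open. The integrality theorems available there assume stronger bounds on $f_\ep$ \cite{HT,NW}. We remove the restriction on the dimension.

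\begin{thmx}\label{A}
Let $n\geqslant2$. Suppose that, along a sequence $\ep\to0$, we have $\sup\cF_\ep(u_\ep)<\infty$ and $\mu_\ep\to\mu$ as Radon measures on $\Omega$. Then $\xi_\ep\to0$ in $L^1_{\rm loc}(\Omega)$, and $\sigma^{-1}\mu$ is the weight of an integral $(n-1)$-varifold with generalised mean curvature $H\in L^2(\mu)$. Moreover,
\[
\int_\Omega|H|^2\,d\mu\leqslant\liminf_{\ep\to0}\frac1\ep\int_\Omega f_\ep^2 .
\]
\end{thmx}

\begin{thmx}[Modified conjecture of De Giorgi]\label{B}
Let $n\geqslant2$, and let $E\Subset\Omega$ be open with $C^2$ boundary. Then
\[
\Gamma(L^1)\text{-}\lim_{\ep\to0}\cF_\ep\,(2\chi_E-1)=\sigma\int_{\partial E}\big(1+|H_{\partial E}|^2\big)\,d\cH^{n-1}.
\]
\end{thmx}

The error in the relevant monotonicity formula contains the positive part $\xi_\ep^+$, which is known to tend to zero \cite{Ch}. We prove that it does so at a power rate in every dimension (Proposition \ref{prop:rate}). Only about $|\log\ep|$ dyadic scales lie above $\ep$, so this makes the error summable at typical points.

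\bigskip

Section \ref{sec:LLG} is devoted to maps $u$ from a closed connected Riemannian manifold $(M^n,g)$, $n\geqslant3$, into $\Sp^2$, evolving by the Landau--Lifshitz--Gilbert equation
\begin{equation}\label{LLG}\tag{LLG}
\partial_tu=\lambda_1\tau(u)+\lambda_2\,u\times\tau(u),\qquad \tau(u):=\Delta u+|\nabla u|^2u,\qquad \lambda_1>0,\ \lambda_2\in\R .
\end{equation}
We write $\mathcal E(u):=\frac12\int_M|\nabla u|^2$. For $\lambda_2=0$ this is the harmonic map flow, but for $\lambda_2\neq0$ no analogue of Struwe's monotonicity formula is known.

Global weak solutions go back to Alouges--Soyeur \cite{AS}. Partially regular ones were constructed by Melcher \cite{Me1} for $n=3$ and by Wang \cite{Wa} for $n\leqslant4$, and Ding--Wang \cite{DW} obtained finite-time singularities for $n=3,4$. These works use a monotonicity inequality on time slices, introduced in this context by Moser (see \cite{Mo2}), which requires $n\leqslant4$. The regularity results we know of for $n\geqslant5$ assume either an additional stationarity condition \cite{Li} or small data in a scale-invariant norm \cite{Me2,LLW}. The following statements hold in all dimensions $n\geqslant3$.

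\begin{thmx}[$\ep$-regularity]\label{C}
There are $r_0,\eta_0>0$, depending only on $(M,g)$, $\lambda_1$ and $\lambda_2$, with the following property. If $u$ is a smooth solution of \eqref{LLG} on $P_r(z)$, with $r\leqslant r_0$ and $\frac12\int_{P_r(z)}|\nabla u|^2\leqslant\eta_0r^n$, then $|\nabla^ju|\leqslant c_jr^{-j}$ on $P_{r/4}(z)$ for all $j\geqslant1$.
\end{thmx}

\begin{thmx}[Partial regularity]\label{D}
Every $u_0\in H^1(M,\Sp^2)$ is the initial value of a global weak solution of \eqref{LLG} which is smooth off a relatively closed set $\Sigma\subset M\times(0,\infty)$. For every $T>0$,
\[
\mathcal P^n\big(\Sigma\cap\{t\leqslant T\}\big)\leqslant c\,T\mathcal E(u_0)
\quad\text{and}\quad
\cH^{n-2}\big(\Sigma\cap\{t=T\}\big)\leqslant c\,\mathcal E(u_0).
\]
\end{thmx}

\begin{thmx}[Finite-time singularities]\label{E}
There is $\eta_*>0$, with the same dependence as $\eta_0$, such that the following holds. Let $u_0:M\to\Sp^2$ be smooth, with $\mathcal E(u_0)<\eta_*$, and suppose that either
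\begin{itemize}
\item[(i)] $u_0$ is not null-homotopic, or
\item[(ii)] $u_0$ is constant outside a ball of radius $r_0$, on which it represents a nonzero element of $\pi_n(\Sp^2)$.
\end{itemize}
Then the smooth solution starting at $u_0$ has maximal existence time $T_{\max}\leqslant c\,\mathcal E(u_0)^{2/(n-2)}$.
\end{thmx}

Data of type (ii) exist on every $M$; see Example \ref{ex:blowup}.

\bigskip
\noindent\textbf{Notation and Conventions.} The letter $c$ stands for positive constants which may change from line to line and never depend on $\ep$. In Section \ref{sec:DG} they may depend on $n$, on $\sup\cF_\ep(u_\ep)$ and on the subdomains $\Omega'\Subset\Omega''\Subset\Omega$ in use. In Section \ref{sec:LLG} they depend on $(M,g)$, $\lambda_1$ and $\lambda_2$. Subscripts record further dependence. We identify integrable functions with measures, and $\omega_{n-1}$ is the volume of the unit ball in $\R^{n-1}$. For $z=(x,t)$ we put $P_r(z):=B_r(x)\times(t-r^2,t)$. Parabolic Hausdorff measure is denoted by $\mathcal P^n$.

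\section{Diffuse interfaces with bounded Willmore energy}\label{sec:DG}

\subsection{The covering lemma and the localised energy}

The following consequence of Besicovitch's covering theorem is used in both parts of the article. It holds in $\R^n$, and for small geodesic balls in a closed manifold \cite[2.8.9, 2.8.14]{Fe}.

\begin{lemma}\label{lem:cover}
Let $\mu,\nu$ be finite measures on an open set $U$, and let $t>0$. If every point of a Borel set $Z$ is the centre of a ball $B\subset U$ with $\mu(B)\leqslant t\nu(B)$, then $\mu(Z)\leqslant ct\nu(U)$.
\end{lemma}
\begin{proof}
Choose a subcover of $Z$ with overlap at most $c$, and sum.
\end{proof}

For the rest of this section, $u=u_\ep$ is as in Theorem \ref{A}. The stress tensor satisfies
\begin{equation}\label{eq:stress}
T_\ep:=e_\ep I-\ep\nabla u\otimes\nabla u,\qquad \Div T_\ep=f_\ep\nabla u,\qquad \operatorname{tr}T_\ep=(n-1)e_\ep-\xi_\ep .
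\end{equation}
Put $a_\ep:=|f_\ep||\nabla u|$, which is bounded in $L^1$ by the Cauchy--Schwarz inequality. The localised energy is
\[
\Theta_\ep(x,r):=\frac{\mu_\ep(B_r(x))}{\omega_{n-1}r^{n-1}} .
\]

\begin{lemma}
If $s<r$, $B_r(x)\Subset\Omega$ and $\mu_\ep(B_s(x))>0$, then
\begin{equation}\label{eq:mono}
\log\frac{\Theta_\ep(x,r)}{\Theta_\ep(x,s)}\geqslant-\int_s^r\frac{\rho^{-1}\xi_\ep(B_\rho(x))+a_\ep(B_\rho(x))}{\mu_\ep(B_\rho(x))}\,d\rho .
\end{equation}
\end{lemma}
\begin{proof}
Integrate the divergence of $T_\ep(y)(y-x)$ over $B_\rho=B_\rho(x)$. Since $T_\ep\leqslant e_\ep I$, we obtain from \eqref{eq:stress}
\[
\rho\frac{d}{d\rho}\mu_\ep(B_\rho)\geqslant(n-1)\mu_\ep(B_\rho)-\xi_\ep(B_\rho)-\rho\,a_\ep(B_\rho)
\quad\text{for a.e. }\rho.
\]
Divide by $\rho\mu_\ep(B_\rho)$ and integrate.
\end{proof}

\subsection{Reduction to regular phase fields}

For $n\geqslant4$ the functions $u_\ep$ need not be locally bounded, so we first replace them by better ones. We need a standard estimate near the wells of $W$, cf. \cite{Ch,RS}.

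\begin{lemma}\label{lem:wells}
For $0\leqslant\delta\leqslant\frac14$,
\[
\int_{\Omega'\cap\{|u|\geqslant1-\delta\}}\Big(e_\ep+\frac{W'(u)^2}\ep\Big)\leqslant c(\delta+\ep^2).
\]
\end{lemma}
\begin{proof}
Let $h(s):=W'(s)$ for $|s|\geqslant1-\delta$, and $h(s):=-\delta(2-\delta)s$ otherwise. Then $h$ is continuous and $hW'\geqslant h^2$. Moreover $h'\geqslant\frac12$ on the first range and $h'\geqslant-2\delta$ on the second. For a cut-off function $\chi$, multiply the definition of $f_\ep$ by $\chi^2h(u)$ and use Young's inequality:
\[
\int\chi^2\Big(\ep h'(u)|\nabla u|^2+\frac{h(u)^2}{2\ep}\Big)\leqslant\ep\int\chi^2f_\ep^2+4\ep^3\int|\nabla\chi|^2|\nabla u|^2\leqslant c\ep^2 .
\]
To justify this test function, truncate $h$ at a large height and use monotone convergence. The claim follows because $W\leqslant c(W')^2$ on $\{|s|\geqslant\frac34\}$.
\end{proof}

\begin{lemma}[Regularisation]\label{lem:reg}
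There are functions $\tilde u_\ep\in C^4(\R^n)$ satisfying
\begin{equation}\label{eq:regular}
|\tilde u_\ep|\leqslant1,\qquad|\nabla^j\tilde u_\ep|\leqslant c\ep^{-j}\quad(1\leqslant j\leqslant4),
\end{equation}
for which $\cF_\ep$ is uniformly bounded on each $\Omega'\Subset\Omega$. The quantities $e_\ep$, $\xi_\ep$ and $T_\ep$ of $\tilde u_\ep$ differ from those of $u_\ep$ by terms tending to zero in $L^1_{\rm loc}(\Omega)$.
\end{lemma}
\begin{proof}
Put $L:=-\ep^2\Delta+2$ and $S(s):=3s-s^3$, so that $Lu=S(u)+\ep f_\ep$. Let $u^{(0)}$ be the truncation of $u$ to $[-1,1]$, extended by zero to $\R^n$, and define
\[
u^{(j+1)}:=L^{-1}S(u^{(j)}).
\]
The kernel of $L^{-1}$ is positive with mass $\frac12$, and its gradient has $L^1$-norm $c/\ep$. Since $|S|\leqslant2$ on $[-1,1]$, each step preserves the bound $|u^{(j)}|\leqslant1$ and gains one derivative at scale $\ep$. Hence $\tilde u:=u^{(4)}$ satisfies \eqref{eq:regular}.

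By Lemma \ref{lem:wells} with $\delta=0$, both $u-u^{(0)}$ and $S(u)-S(u^{(0)})$ are $O(\ep^{3/2})$ in $L^2_{\rm loc}$. Suppose the same is true of $S(u)-S(u^{(j)})$, and let $w:=u^{(j+1)}-u$. Then $Lw=S(u^{(j)})-S(u)-\ep f_\ep$ is $O(\ep^{3/2})$ in $L^2_{\rm loc}$, so
\[
\int_{\Omega'}\big(\ep^2|\nabla w|^2+w^2\big)\leqslant c\ep^3+c\ep^2\int_{\Omega''}w^2 .
\]
As $w$ is bounded in $L^2(\Omega)$, two applications of this inequality bound its left side by $c\ep^3$. Since $S$ is Lipschitz on $[-1,1]$, comparison with $S(u^{(0)})$ continues the induction.

The diffuse mean curvature of $\tilde u$ equals $\ep^{-1}(S(u^{(3)})-S(u^{(4)}))$, so it is $O(\ep^{1/2})$ in $L^2_{\rm loc}$. Finally, $\ep\int_{\Omega'}|\nabla(\tilde u-u)|^2\leqslant c\ep^2$, and
\[
\frac1\ep\int_{\Omega'}|W(\tilde u)-W(u)|\leqslant\frac c\ep\int_{\Omega'}|\tilde u-u^{(0)}|+\mu_\ep(\Omega'\cap\{|u|\geqslant1\})\leqslant c\ep^{1/2}.\qedhere
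\]
\end{proof}

Until \S\ref{sec:gamma} we replace $u_\ep$ by $\tilde u_\ep$, and so assume \eqref{eq:regular}. All the arguments there are local.

\subsection{A power rate for the positive discrepancy}

The next lemma is a quantitative form of Modica's inequality \cite{Md}. The auxiliary function in its proof follows \cite{Ch,HT}.

\begin{lemma}\label{lem:modica}
Let $v\in C^3(\overline B_R)$ satisfy $|v|\leqslant1$ and $|\nabla v|^2\leqslant K$. Suppose that $h:=\Delta v-W'(v)$ satisfies $|h|+|\nabla h|\leqslant R^{-1}$. If $R$ is large in terms of $K$ and $n$, then $\frac12|\nabla v|^2-W(v)\leqslant2R^{-1/3}$ at the origin.
\end{lemma}
\begin{proof}
Put $\delta:=R^{-1/3}$, $G(s):=\delta(2-s^2)$ and
\[
\psi:=\tfrac12|\nabla v|^2-W(v)-G(v)-K|y|^2/R^2 .
\]
It suffices to show that $\psi\leqslant0$. Otherwise $\psi$ has a positive maximum, necessarily in the interior. At that point $|\nabla v|^2\geqslant2(W+\delta)$, so $|W'+G'|\leqslant c|\nabla v|$. The equation $\nabla\psi=0$ reads
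\[
\nabla^2v\,\nabla v=(W'+G')\nabla v+O(R^{-1}),
\]
whence $|\nabla^2v|^2\geqslant(W'+G')^2-c_K/R$. Therefore
\begin{align*}
0\geqslant\Delta\psi&=|\nabla^2v|^2+\langle\nabla v,\nabla h\rangle-(W'+G')(W'+h)+2\delta|\nabla v|^2-2nK/R^2\\
&\geqslant G'(W'+G')+4\delta^2-c_K/R .
\end{align*}
Since $G'W'\geqslant0$ on $[-1,1]$, this gives $4R^{-2/3}\leqslant c_K/R$, which is false for large $R$.
\end{proof}

\begin{proposition}\label{prop:rate}
There is $\gamma=\gamma(n)>0$ such that $\xi_\ep^+(\Omega')\leqslant c\ep^\gamma$.
\end{proposition}
\begin{proof}
Let $v(y):=u(\ep y)$ and $h:=\Delta v-W'(v)$. By \eqref{eq:regular}, $h$ is bounded in $C^2$, and the Willmore bound gives $\int_{\Omega''/\ep}h^2\leqslant c\ep^{3-n}$. Set $R:=\ep^{-1/(2n+4)}$.

If $|h|+|\nabla h|>R^{-1}$ at a point $y$, then $\int_{B_1(y)}h^2\geqslant c^{-1}R^{-n-4}$. This follows from the interpolation inequality
\[
|h(y)|+|\nabla h(y)|\leqslant c\rho+c\rho^{-1-n/2}\|h\|_{L^2(B_1(y))},
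\]
with $\rho$ a small multiple of $R^{-1}$. Near $\Omega'/\ep$, a $2$-separated set of such points thus has at most $cR^{n+4}\ep^{3-n}$ elements.

Let $Z$ be the set of $x\in\Omega'$ for which $\overline B_R(x/\ep)$ contains such a point. Then $|Z|\leqslant cR^{2n+4}\ep^3=c\ep^2$. Since $e_\ep\leqslant c/\ep$, we get $\mu_\ep(Z)\leqslant c\ep$. On $\Omega'\setminus Z$, Lemma \ref{lem:modica} gives $\xi_\ep\leqslant2R^{-1/3}/\ep$.

The set $\Omega'\cap\{|u|<1-\delta\}$ has volume at most $c\ep\delta^{-2}$. On its complement we use $\xi_\ep^+\leqslant e_\ep$ and Lemma \ref{lem:wells}. Altogether,
\[
\xi_\ep^+(\Omega')\leqslant c\big(\ep+\delta+R^{-1/3}\delta^{-2}\big),
\]
and we choose $\delta=R^{-1/9}$.
\end{proof}

\subsection{Almost-monotonicity at typical points and a density gap}

Fix $r_1<\min\{1,\dist(\Omega',\partial\Omega'')\}$. For a measure $\nu$ and $x\in\Omega'\cap\operatorname{spt}\mu_\ep$, let
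\[
\cM_\ep\nu(x):=\sup_{0<r\leqslant r_1}\frac{\nu(B_r(x))}{\mu_\ep(B_r(x))}.
\]
By Lemma \ref{lem:cover},
\begin{equation}\label{eq:weak11}
\mu_\ep(\Omega'\cap\{\cM_\ep\nu>t\})\leqslant c\,\nu(\Omega'')/t .
\end{equation}
Inequality \eqref{eq:mono} now becomes the almost-monotonicity formula
\begin{equation}\label{eq:almost}
\Theta_\ep(x,s)\leqslant\exp\big(|\log\ep|\,\cM_\ep\xi_\ep^+(x)+\cM_\ep a_\ep(x)\big)\,\Theta_\ep(x,r),\qquad\ep\leqslant s\leqslant r\leqslant r_1 .
\end{equation}

\begin{proposition}[Density gap and equipartition]\label{prop:gap}
For $\mu$-a.e. $x$ we have $\liminf_{r\to0}r^{1-n}\mu(B_r(x))>0$. Moreover $\xi_\ep\to0$ in $L^1_{\rm loc}(\Omega)$.
\end{proposition}
\begin{proof}
For $K\geqslant4$, call $x\in\Omega'$ \emph{$K$-typical} if
\[
|u(x)|\leqslant1-K^{-1},\qquad\cM_\ep a_\ep(x)\leqslant K,\qquad\cM_\ep\xi^+_\ep(x)\leqslant\ep^{\gamma/2}.
\]
By Lemma \ref{lem:wells}, Proposition \ref{prop:rate} and \eqref{eq:weak11}, the other points of $\Omega'$ have $\mu_\ep$-measure at most $c/K+o(1)$. At a $K$-typical point, the bound $|\nabla u|\leqslant c/\ep$ gives $\Theta_\ep(x,\ep)\geqslant c_K^{-1}$. By \eqref{eq:almost}, we then have $\Theta_\ep(x,r)\geqslant c_K^{-1}$ for all $r\in[\ep,r_1]$.

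Along a subsequence, the closures of the $K$-typical sets converge in the Hausdorff sense to a compact set $A_K$, possibly empty. Then $\mu(\Omega'\setminus A_K)\leqslant c/K$, and $\mu(B_r(x))\geqslant c_K^{-1}r^{n-1}$ for $x\in A_K$ and $r\leqslant r_1$. Letting $K\to\infty$ proves the first assertion.

Pass to any subsequence along which $a_\ep\to a$ and $\xi_\ep^-\to\vartheta\mu$ as measures, where $0\leqslant\vartheta\leqslant1$. Recall that $\xi_\ep^+\to0$. For $x\in\operatorname{spt}\mu$ and a.e. $s<r$, dominated convergence in \eqref{eq:mono} gives
\[
\log\frac{r^{1-n}\mu(B_r(x))}{s^{1-n}\mu(B_s(x))}\geqslant\int_s^r\Big(\frac1\rho\fint_{B_\rho(x)}\vartheta\,d\mu-\frac{a(B_\rho(x))}{\mu(B_\rho(x))}\Big)d\rho .
\]
At $\mu$-a.e. $x$, as $\rho\to0$, the average tends to $\vartheta(x)$ and the last quotient stays bounded. By the first assertion, the left side is bounded above as $s\to0$. Hence $\vartheta=0$ $\mu$-a.e.
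\end{proof}

Let $V_\ep$ be the varifold with weight $\mu_\ep$ and tangent planes $(\nabla u)^\perp$, with a fixed plane chosen where $\nabla u=0$. Pass to a subsequence with $V_\ep\to V$. If $\nu$ is the unit normal of the plane, then $T_\ep=e_\ep(I-\nu\otimes\nu)-\xi_\ep\,\nu\otimes\nu$. Proposition \ref{prop:gap} therefore gives
\begin{equation}\label{eq:firstvar}
\delta V(X)=\lim_{\ep\to0}\int\langle T_\ep,\nabla X\rangle=-\lim_{\ep\to0}\int f_\ep\langle\nabla u,X\rangle,\qquad X\in C^1_c(\Omega,\R^n).
\end{equation}
Thus $V$ has locally bounded first variation and positive density almost everywhere. By Allard's rectifiability theorem \cite[5.5]{Al}, such a varifold is rectifiable.

\subsection{Integrality}

We count transition layers along normal lines, as in \cite{Al,HT,RS}, but only at typical points.

\begin{proposition}\label{prop:integral}
The multiplicity of $V$ belongs to $\sigma\mathbb N$ at $\mu$-a.e. point.
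\end{proposition}
\begin{proof}
\emph{Step 1: blow-up.} We may assume that $f_\ep^2/\ep$ converges to a measure $b$. At $\mu$-a.e. $x_0$, the varifold $V$ has a tangent plane with multiplicity $\theta\in(0,\infty)$, and $b(\overline B_r(x_0))=O(r^{n-1})$. Fix such a point and take the plane to be $\{x_n=0\}$.

Dilation by $r^{-1}$ about $x_0$ replaces $\ep$ by $\ep/r$ and preserves \eqref{eq:regular}. It multiplies the masses of $\mu_\ep$ and $\xi_\ep$ by $r^{1-n}$, and that of $f_\ep^2/\ep$ by $r^{3-n}$. Let $r\to0$ sufficiently slowly relative to $\ep$. We obtain functions $u_k$ on $B_4$, with parameters $\ep_k\to0$, such that
\[
\mu_k\to\theta\,\cH^{n-1}\llcorner\{x_n=0\},\qquad\xi_k^+(B_3)\leqslant\ep_k^{\gamma/2},\qquad\zeta_k(B_3)\to0 .
\]
Here $\nabla'$ denotes the gradient in $x_1,\dots,x_{n-1}$, and
\[
\zeta_k:=a_k+|\xi_k|+\ep_k|\nabla'u_k|^2+f_k^2/\ep_k .
\]
Let $Q:=B_1^{n-1}\times(-1,1)$. Using radii at most $1$ in the maximal functions, set
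\[
G_k:=\big\{x\in Q:\ |x_n|\leqslant t_k,\ \cM_k\zeta_k(x)\leqslant t_k,\ \cM_k\xi_k^+(x)\leqslant\ep_k^{\gamma/4}\big\}.
\]
If $t_k\to0$ slowly enough, then $\mu_k(Q\setminus G_k)\to0$ by \eqref{eq:weak11}. By \eqref{eq:almost}, uniformly for $x\in G_k$,
\begin{equation}\label{eq:sharp}
\Theta_k(x,s)\leqslant(1+o(1))\,\Theta_k(x,r)\quad(\ep_k\leqslant s\leqslant r\leqslant1),\qquad\Theta_k(x,1)\to\theta .
\end{equation}
Fix $\delta\in(0,\frac14)$ and put $A_k:=G_k\cap\{|u_k|\leqslant1-\delta\}$. Lemma \ref{lem:wells}, applied to $u_k$, gives $\mu_k(Q\setminus A_k)\leqslant c\delta+o(1)$.

\emph{Step 2: one layer.} Let $x_k\in A_k$. By \eqref{eq:regular}, the functions $u_k(x_k+\ep_ky)$ subconverge in $C^3_{\rm loc}(\R^n)$ to some $v$ with $|v(0)|<1$. By \eqref{eq:sharp} and the bound on $\cM_k\zeta_k$, this limit satisfies $\nabla'v=0$, $|\nabla v|^2=2W(v)$ and $\Delta v=W'(v)$. Hence
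\[
v=\pm\tanh\big((y_n-y_*)/\sqrt2\big)
\]
for some $y_*\in\R$. This profile has energy $\sigma$ on each vertical line.

\emph{Step 3: several layers.} Let $x_k^1,\dots,x_k^N\in A_k$ lie on one vertical line, with $|x_k^i-x_k^j|/\ep_k\to\infty$ for $i\ne j$. Let $d_k$ be the diameter of this set. We claim that
\begin{equation}\label{eq:stack}
\liminf_k\Theta_k(x_k^1,r_k)\geqslant N\sigma\qquad\text{whenever}\quad r_k\leqslant1,\quad\frac{r_k}{\ep_k+d_k}\to\infty .
\end{equation}
We argue by induction on $N$, passing freely to subsequences. The case $N=1$ follows from Step 2 and \eqref{eq:sharp}.

For $N>1$, dilate by $d_k^{-1}$ about $x_k^1$. The points converge to at least two distinct points $p_l\in[-1,1]$ of the vertical axis, and each $p_l$ is the limit of $N_l<N$ of them. By \eqref{eq:sharp}, the rescaled energies converge to a Radon measure $\tilde\mu$ on $\R^n$. The bound on $\cM_k\zeta_k(x_k^1)$ shows that the rescaled measures $a_k$ and $\ep_k|\nabla'u_k|^2$ tend to zero locally. The first $n-1$ components of the divergence identity in \eqref{eq:stress} then give $\nabla'\tilde\mu=0$. Thus $\tilde\mu=\mathcal L^{n-1}\times\nu$ for a measure $\nu$ on $\R$.

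Apply the induction hypothesis to the points tending to $p_l$, centred at one of them, with radii $sd_k$ for a fixed $s>0$. This gives
\[
N_l\sigma\,\omega_{n-1}s^{n-1}\leqslant\tilde\mu(\overline B_s(p_l))\leqslant\omega_{n-1}s^{n-1}\nu([p_l-s,p_l+s]).
\]
Hence $\nu(\{p_l\})\geqslant N_l\sigma$. Summing over $l$, we obtain for every $L>1$
\[
\liminf_k\Theta_k(x_k^1,Ld_k)\geqslant N\sigma(1-L^{-2})^{(n-1)/2}.
\]
Together with \eqref{eq:sharp}, this proves \eqref{eq:stack}. Since $d_k\leqslant2t_k\to0$, we may take $r_k=1$ and conclude that $N\leqslant N_0:=\lfloor\theta/\sigma\rfloor$.

\emph{Step 4: counting.} Let $\ell_k$ be any sequence of vertical lines. Passing to subsequences, select successively sequences of points of $\ell_k\cap A_k$ whose mutual distances, divided by $\ep_k$, tend to infinity. By Step 3 this process stops after at most $N_0$ selections. Then $\ell_k\cap A_k$ lies within distance $L\ep_k$ of the selected points, for some fixed $L$. Step 2 now yields
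\[
\limsup_k\ \sup_{\ell\text{ vertical}}\int_{\ell\cap A_k}e_k\,d\cH^1\leqslant N_0\sigma .
\]
By Fubini's theorem, $\theta\omega_{n-1}=\lim\mu_k(Q)\leqslant N_0\sigma\omega_{n-1}+c\delta$. Letting $\delta\to0$ gives $\theta=N_0\sigma$.
\end{proof}

\subsection{The $\Gamma$-limit}\label{sec:gamma}

\begin{proof}[Proof of Theorem \ref{A}]
By Lemma \ref{lem:reg}, Propositions \ref{prop:gap} and \ref{prop:integral} and formula \eqref{eq:firstvar} also hold for the original sequence. A rectifiable varifold is determined by its weight, so $V$ does not depend on the subsequence. Since $\ep|\nabla u|^2=e_\ep+\xi_\ep\to\mu$, formula \eqref{eq:firstvar} gives
\[
|\delta V(X)|^2\leqslant\Big(\liminf_{\ep\to0}\frac1\ep\int_\Omega f_\ep^2\Big)\int_\Omega|X|^2\,d\mu .
\]
The Riesz representation theorem provides $H$ and the stated bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Let $u_\ep\to2\chi_E-1$ in $L^1$, with $\liminf\cF_\ep(u_\ep)<\infty$. Pass to a subsequence realising the lower limit, with $\mu_\ep\to\mu$. As in \cite{MM}, the inequality $e_\ep\geqslant|\nabla\int_0^{u_\ep}\sqrt{2W}|$ gives $\mu\geqslant\sigma\cH^{n-1}\llcorner\partial E$.

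We use the following theorem of Menne \cite{Mn}; see also Sch\"atzle \cite{Sc}. An integral varifold with locally bounded first variation is covered, up to a null set, by countably many $C^2$ submanifolds of the same dimension, and its mean curvature agrees with theirs almost everywhere. Two $C^2$ hypersurfaces have the same mean curvature vector almost everywhere on their intersection. Hence $H=H_{\partial E}$ a.e. on $\partial E$, and Theorem \ref{A} gives
\[
\liminf_{\ep\to0}\cF_\ep(u_\ep)\geqslant\int_\Omega(1+|H|^2)\,d\mu\geqslant\sigma\int_{\partial E}(1+|H_{\partial E}|^2)\,d\cH^{n-1}.
\]

The recovery sequence is that of \cite{BP}. Let $d$ be the signed distance to $\partial E$, positive in $E$, and let $\phi(s):=\tanh(s/\sqrt2)$. Take $u_\ep=\phi(d/\ep)$ in a fixed collar of $\partial E$, and interpolate to $\pm1$ outside it at exponentially small cost. In the collar, $e_\ep=\ep^{-1}\phi'(d/\ep)^2$ and $f_\ep=-\phi'(d/\ep)\Delta d$. Since $\int_\R(\phi')^2=\sigma$, the coarea formula gives the required limit.
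\end{proof}

\section{The Landau--Lifshitz--Gilbert flow}\label{sec:LLG}

\subsection{Penalised solutions}

We now redefine $e$ and $f$ for vector-valued maps. For $\ep>0$ and $u$ with values in the closed unit ball of $\R^3$, put
\[
q:=1-|u|^2,\qquad e:=\frac12|\nabla u|^2+\frac{q^2}{4\ep^2},\qquad f:=\Delta u+\frac{qu}{\ep^2}.
\]
For $\ep=0$ we require $|u|=1$, and put $e:=\frac12|\nabla u|^2$ and $f:=\tau(u)$. In both cases, if $u\in W^{2,2}$, then
\begin{equation}\label{eq:laws}
\Div(e\,g-\nabla u\otimes\nabla u)=-\langle f,\nabla u\rangle,\qquad\Div(u\times\nabla u)=u\times f .
\end{equation}
Define real numbers $\alpha>0$ and $\beta$ by $\alpha+i\beta=(\lambda_1+i\lambda_2)^{-1}$.

\begin{definition}
For $\ep\geqslant0$, an \emph{$\ep$-solution} is a time-dependent map $u$ as above, with $\partial_tu,\nabla^2u\in L^2_{\rm loc}$, such that
\begin{equation}\label{eq:pen}
\alpha\,\partial_tu+\beta\,u\times\partial_tu=f .
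\end{equation}
\end{definition}

For $\ep=0$ this equation is equivalent to \eqref{LLG}. Multiplying \eqref{eq:pen} by $\chi^2\partial_tu$, for a space-time cut-off function $\chi$, gives the local energy inequality
\begin{equation}\label{eq:local}
\sup_{t-r^2<s<t}\int_{B_r(x)}e(\cdot,s)+\int_{P_r(x,t)}\big(|\partial_tu|^2+|f|^2\big)\leqslant\frac c{r^2}\int_{P_{2r}(x,t)}e .
\end{equation}

\begin{lemma}[cf. \cite{AS}]\label{lem:exist}
For $u_0\in H^1(M,\Sp^2)$ and $\ep>0$, there is a global $\ep$-solution starting at $u_0$, with
\[
\int_Me(\cdot,t)+\alpha\int_0^t\!\!\int_M|\partial_tu|^2\leqslant\mathcal E(u_0).
\]
Any weak $H^1$-limit of $\ep_k$-solutions with locally bounded energy and $\ep_k\to0$ is a weak solution of \eqref{LLG}. This means that $|u|=1$ and, in the sense of distributions,
\begin{equation}\label{eq:divform}
\partial_tu=\Div(\lambda_1\nabla u+\lambda_2\,u\times\nabla u)+\lambda_1|\nabla u|^2u .
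\end{equation}
\end{lemma}
\begin{proof}
Put $\pi(u):=u/\max\{1,|u|\}$ and apply Galerkin's method to
\[
\alpha\partial_tu+\beta\pi(u)\times\partial_tu=\Delta u+\ep^{-2}q^+u .
\]
The matrix multiplying the time derivative has symmetric part $\alpha I$, so the finite-dimensional systems are solvable. Testing with $\partial_tu$ gives the energy bound, which allows passage to the limit. Testing the limit equation with $u-\pi(u)$ shows that $\int((|u|-1)^+)^2$ is nonincreasing. Hence $|u|\leqslant1$, and the equation gives $\Delta u\in L^2_{\rm loc}$.

For the last assertion, the energy bound forces $|u|=1$ in the limit, and the identity
\begin{equation}\label{eq:cross}
u\times(\alpha\partial_tu+\beta u\times\partial_tu)=\Div(u\times\nabla u)
\end{equation}
passes to weak limits. Testing it with $u\times\varphi$, for smooth $\varphi$, gives $\alpha\partial_tu+\beta u\times\partial_tu=\tau(u)$. Combined with \eqref{eq:cross}, this is \eqref{eq:divform}.
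\end{proof}

\subsection{A Caccioppoli inequality on time slices}

Let $r_M>0$ be so small that balls of radius at most $4r_M$, rescaled to unit size, are $C^2$-close to Euclidean balls in normal coordinates. The next estimate is where the restriction $n\leqslant4$ is removed. It requires no smallness of $f$.

We use Hardy--BMO duality, as in Evans' theorem on stationary harmonic maps \cite{Ev}, in the following form \cite{CLMS,FS}. If $X\in L^2(B_1,\R^n)$ is divergence-free, $v\in H^1(B_1)$, and $b\in L^\infty(\R^n)$ is supported in $\overline B_{7/8}$, then
\begin{equation}\label{eq:clms}
\Big|\int\langle X,\nabla v\rangle\,b\Big|\leqslant c\|X\|_{L^2}\|\nabla v\|_{L^2}\|b\|_{\rm BMO}.
\end{equation}
Our map need not be small in BMO, so we shall smooth it on the set of atypical points.

\begin{proposition}\label{prop:cacc}
For each $\delta>0$ there are $\eta,c_\delta>0$ with the following property. Let $r\leqslant r_M$ and $0\leqslant\ep\leqslant\eta r$, and let $u\in W^{2,2}(B_r)$ be as above, with $\int_{B_r}e\leqslant\eta r^{n-2}$. Then, for every $p\in\R^3$,
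\[
\int_{B_{r/2}}e\leqslant\delta\int_{B_r}\big(e+r^2|f|^2\big)+\frac{c_\delta}{r^2}\int_{B_r}|u-p|^2 .
\]
\end{proposition}
\begin{proof}
Rescale so that $r=1$. We may take $p$ to be the mean of $u$. Write
\[
E:=\int_{B_1}e,\qquad\Phi:=\int_{B_1}|f|^2,\qquad D:=\int_{B_1}|u-p|^2\leqslant cE .
\]
Let $s\in(0,\frac1{16})$ and $\eta:=s^n$. The constants $c$ below do not depend on $s$.

\emph{Step 1: almost-monotonicity at typical points.} Let $Z$ be the open set of $x\in B_{7/8}$ such that
\[
\int_{B_\rho(x)}e<\rho\int_{B_\rho(x)}|f|^2\quad\text{for some }\rho\leqslant s .
\]
By Lemma \ref{lem:cover},
\begin{equation}\label{eq:Z}
\int_Ze\leqslant cs\Phi .
\end{equation}
Fix $x\in B_{7/8}\setminus Z$ and put $I(\rho):=\int_{B_\rho(x)}e$. Pair the first identity in \eqref{eq:laws} with $\frac12\nabla\dist(x,\cdot)^2$, whose covariant derivative is $g+O(\rho^2)$ on $B_\rho(x)$. Since $ne-|\nabla u|^2\geqslant(n-2)e$, we obtain for a.e. $\rho\leqslant s$
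\[
\rho I'\geqslant(n-2-c\rho^2)I-\rho(2I)^{1/2}\Big(\int_{B_\rho(x)}|f|^2\Big)^{1/2}\geqslant(n-2-c\rho^{1/2})I .
\]
Thus $\exp(c\rho^{1/2})\rho^{2-n}I(\rho)$ is nondecreasing. Since $I(s)\leqslant s^n$, it follows that
\begin{equation}\label{eq:typ}
\fint_{B_\rho(x)}e\leqslant\frac{cs^2}{\rho^2},\qquad\fint_{B_\rho(x)}|f|^2\leqslant\frac{cs^2}{\rho^3}\qquad(x\in B_{7/8}\setminus Z,\ \rho\leqslant s).
\end{equation}

\emph{Step 2: smoothing on $Z$.} Work in normal coordinates. Let $\chi$ be a cut-off function supported in $B_{3/4}$ and equal to $1$ on $B_{1/2}$. Put $w:=\chi(u-p)$ and $G:=\R^n\setminus Z$. Then
\begin{equation}\label{eq:morreyG}
\int_{B_\rho(x)}|\nabla w|^2\leqslant cs^2\rho^{n-2}\qquad\text{for all }x\in G,\ \rho>0 .
\end{equation}
For $\rho\leqslant s/2$ this follows from \eqref{eq:typ} and $|\nabla w|^2\leqslant c(e+1)$, the integral being zero if $x\notin B_{7/8}$. For larger $\rho$ it follows from $\int|\nabla w|^2\leqslant cs^n$.

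With Euclidean distances and averages, define
\[
d(x):=\tfrac12\dist(x,G),\qquad b(x):=\fint_{|y|<1}w(x+d(x)y)\,dy .
\]
The maps $x\mapsto x+d(x)y$ are uniformly bi-Lipschitz. Hence
\[
|b|\leqslant2,\qquad\|b\|_{L^2}^2\leqslant cD,\qquad\|\nabla b\|_{L^2}^2\leqslant cE,\qquad\|b\|_{L^n}\leqslant cD^{1/n}\leqslant cs .
\]
Moreover $b=w$ and $\nabla b=\nabla w$ a.e. on $G$, so $b$ is supported in $\overline B_{7/8}$.

We claim that $b$ satisfies the bound \eqref{eq:morreyG} at every centre $x\in\R^n$. If $\rho\geqslant d(x)$, the maps above send $B_\rho(x)$ into a ball of radius $5\rho$ centred on $G$, and the claim follows. If $\rho<d(x)$, then $d$ is comparable to $d(x)$ on $B_\rho(x)$. At points $x'$ of this ball, \eqref{eq:morreyG} gives
\[
|\nabla b(x')|\leqslant c\fint_{B_{d(x')}(x')}|\nabla w|\leqslant\frac{cs}{d(x)},
\]
and the claim follows again. By Poincar\'e's inequality, $\|b\|_{\rm BMO}\leqslant cs$.

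\emph{Step 3: the tangential energy.} Let $j:=u\times\nabla u$. Testing the second identity in \eqref{eq:laws} with $u\times b$ gives
\begin{equation}\label{eq:test}
\int\langle j,u\times\nabla b\rangle=-\int\langle u\times f,u\times b\rangle-\int\langle j,\nabla u\times b\rangle .
\end{equation}
Solve $\Delta\varphi=u\times f$ with $\varphi\in H^1_0(B_1)$. Then $\|\nabla\varphi\|_{L^{2n/(n-2)}}\leqslant c\Phi^{1/2}$, and $j-\nabla\varphi$ is divergence-free. Split $j$ accordingly in the last integral. Apply \eqref{eq:clms} to the vector densities given by the components of $j-\nabla\varphi$, and H\"older's inequality with $\|b\|_{L^n}\leqslant cs$ to the rest. The right side of \eqref{eq:test} is then at most
\[
c(\Phi D)^{1/2}+cs(E+\Phi).
\]
On the left side, $Z$ contributes at most $c(s\Phi E)^{1/2}$ in absolute value, by \eqref{eq:Z}. The contribution of $G$ differs from $\int_G\chi|j|^2$ by at most $c(ED)^{1/2}$. Using \eqref{eq:Z} once more, we get
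\begin{equation}\label{eq:tangential}
\int_{B_{1/2}}|j|^2\leqslant cs^{1/2}(E+\Phi)+cs^{-1}D .
\end{equation}
If $\ep=0$, then $|j|^2=2e$, and we conclude by choosing $s$ small.

\emph{Step 4: the normal energy.} Let $\ep>0$, and note that $\ep\leqslant s$. Since $|\Delta u|\leqslant|f|+q/\ep^2$, the bounds \eqref{eq:typ} give, for $x\in B_{7/8}\setminus Z$,
\[
\rho^2\fint_{B_\rho(x)}|\Delta u|\leqslant cs\big(\rho^{1/2}+\rho/\ep\big)\qquad(\rho\leqslant\ep).
\]
Summing over dyadic radii, $\int_{B_\ep(x)}|\Delta u|\dist(x,\cdot)^{2-n}\leqslant cs$. Green's representation formula and Poincar\'e's inequality then yield $\fint_{B_\ep(x)}|u-u(x)|\leqslant cs$ for a.e. such $x$. Also $\fint_{B_\ep(x)}q\leqslant cs$, by \eqref{eq:typ}. Hence $q\leqslant cs$ a.e. on $B_{7/8}\setminus Z$, and \eqref{eq:Z} gives
\begin{equation}\label{eq:qe}
\int_{B_{7/8}}q\,e\leqslant cs(E+\Phi).
\end{equation}
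Now test the equation $-\frac12\Delta q+\ep^{-2}|u|^2q=|\nabla u|^2+\langle u,f\rangle$ with $\chi^2q$. Using \eqref{eq:qe} and $\int q^2\leqslant4s^2E$, we obtain
\[
\int_{B_{1/2}}\big(|\nabla q|^2+\ep^{-2}|u|^2q^2\big)\leqslant cs(E+\Phi).
\]
Finally,
\[
e=qe+\tfrac12|j|^2+\tfrac18|\nabla q|^2+\tfrac14\ep^{-2}|u|^2q^2 .
\]
So $\int_{B_{1/2}}e$ obeys the same bound as in \eqref{eq:tangential}, and we choose $s$ small.
\end{proof}

\subsection{Energy decay and $\ep$-regularity}

For an $\ep$-solution, the scale-invariant localised energy is
\[
\Psi(z,r):=r^{-n}\int_{P_r(z)}e .
\]

\begin{lemma}[Decay]\label{lem:decay}
There are $\kappa\in(0,\frac18)$ and $\eta_1\in(0,r_M)$ with the following property. If $r\leqslant\eta_1$, $\ep\leqslant\eta_1r$ and $\Psi(z,r)\leqslant\eta_1$, then $\Psi(z,\kappa r)\leqslant\kappa^{3/2}\Psi(z,r)$.
\end{lemma}
\begin{proof}
Suppose that the statement fails for a given $\kappa$ and every $\eta_1$. After rescaling, we obtain $\ep_k$-solutions $u_k$ on $P_1=P_1(0,0)$ which violate it. Here $\ep_k\to0$, the metrics converge to the Euclidean one, and $0<m_k^2:=\int_{P_1}e_k\to0$.

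Let $p_k$ be the mean of $u_k$ on $P_{1/2}$, and put $v_k:=(u_k-p_k)/m_k$. By \eqref{eq:local}, a subsequence converges weakly in $H^1(P_{1/2})$ and strongly in $L^2$ to some $v$ with $\|v\|_{H^1}\leqslant c$. We may assume $p_k\to p$.

Since $\|q_k\|_{L^2}\leqslant2\ep_km_k$, we have $|p|=1$. Differentiating $q_k/m_k\to0$ shows that $\langle p,v\rangle$ is constant, hence zero. Divide \eqref{eq:cross} by $m_k$ and pass to the limit. Identifying $p^\perp$ with $\mathbb C$, we find
\[
(\alpha+i\beta)\partial_tv=\Delta v .
\]
This equation is parabolic with constant coefficients, so $|\nabla v|+|\partial_tv|\leqslant c$ on $P_{1/4}$.

Put $m(\rho):=\limsup_km_k^{-2}\int_{P_\rho}e_k$, and fix $\rho\leqslant\frac18$ and $\delta>0$. For large $k$, \eqref{eq:local} allows us to apply Proposition \ref{prop:cacc} on $B_{2\rho}$ at a.e. time in $(-\rho^2,0)$. We do so with the constant vector $p_k+m_kv(0,0)$. Integrating in time, and using \eqref{eq:local} to bound the term in $f$, we get
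\[
m(\rho)\leqslant c\delta\,m(4\rho)+c_\delta\,\rho^{n+2}.
\]
Fix $\delta$ so that $c\delta\,4^{n+2}\leqslant\frac12$. Since $m\leqslant1$, iteration gives $m(\rho)\leqslant c_*\rho^{n+2}$, with $c_*$ independent of $\kappa$. But $m(\kappa)\geqslant\kappa^{n+3/2}$ by assumption. This is a contradiction once $c_*\kappa^{1/2}<1$.
\end{proof}

\begin{theorem}\label{thm:epsreg}
Let $r_0:=\eta_1$ and $\eta_0:=2^{-n}\eta_1$. Let $u_k$ be $\ep_k$-solutions on $P_r(z)$, with $r\leqslant r_0$, $0\leqslant\ep_k\to0$ and $\Psi_k(z,r)\leqslant\eta_0$. If $u_k\to u$ weakly in $H^1_{\rm loc}$, then $u$ is smooth on $P_{r/4}(z)$, and $|\nabla^ju|\leqslant c_jr^{-j}$ there.
\end{theorem}
\begin{proof}
Rescale so that $r=1$. Iterate Lemma \ref{lem:decay} at each $z'\in P_{1/2}(z)$, starting from radius $\frac12$. For any fixed $\rho$, the iteration reaches radius $\rho$ once $k$ is large. By \eqref{eq:local} and lower semicontinuity,
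\begin{equation}\label{eq:morrey}
\fint_{P_\rho(z')}\big(|\nabla u|^2+\rho^2|\partial_tu|^2\big)\leqslant c\rho^{-1/2}\qquad(\rho\leqslant\tfrac14).
\end{equation}
By Campanato's lemma, $u$ is H\"older continuous with parabolic exponent $\frac34$ on $P_{7/16}(z)$, with a uniform bound.

We next bound the gradient. Equation \eqref{eq:divform} is a strongly parabolic system, because $\lambda_1I+\lambda_2\,u\times$ has symmetric part $\lambda_1I$. Let $z'\in P_{3/8}(z)$, and let $L_0$ be the principal part of the system in local coordinates, with coefficients frozen at $z'$. Let $w$ be $u-u(z')$ multiplied by a cut-off function of fixed size around $z'$. Then $L_0w=\Div F+h$, and \eqref{eq:morrey} together with the H\"older bound gives
\[
\fint_{P_\rho(z')}|F|\leqslant c\rho^{3/4}\rho^{-1/4}=c\rho^{1/2},\qquad\fint_{P_\rho(z')}|h|\leqslant c\rho^{-1/2}.
\]
At parabolic distance $\rho$, the fundamental matrix $\Gamma$ of $L_0$ satisfies $|\nabla\Gamma|\leqslant c\rho^{-n-1}$ and $|\nabla^2\Gamma|\leqslant c\rho^{-n-2}$. The same bounds hold uniformly for its mollifications, taken one-sided in time. Summing over dyadic cylinders, the mollifications of $\nabla w$ at $z'$ are bounded by $c\sum_{l\geqslant0}2^{-l/2}$.

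Thus $|\nabla u|\leqslant c$ a.e. on $P_{3/8}(z)$. Equation \eqref{eq:divform} is now a linear strongly parabolic system with H\"older coefficients and bounded right side. Interior Schauder estimates and bootstrapping finish the proof.
\end{proof}

Theorem \ref{C} is the case $\ep_k=0$, $u_k=u$.

\subsection{Partial regularity and finite-time singularities}

\begin{proof}[Proof of Theorem \ref{D}]
Take the solutions of Lemma \ref{lem:exist} with $\ep_k\to0$. A subsequence converges weakly in $H^1$, on bounded time intervals, to a weak solution $u$ with initial value $u_0$. We may assume that $e_k\,dx\,dt$ converges to a measure $\mu$, and then
\[
\mu(M\times[t_1,t_2])\leqslant(t_2-t_1)\,\mathcal E(u_0).
\]
Let $\Sigma$ be the complement of the largest open set on which $u$ is smooth. Put $Q_r(x,t):=\overline B_r(x)\times[t-r^2,t+r^2]$. For $(x,t)\in\Sigma$ and $r<\min\{r_0,\sqrt t\}$, we have
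\[
\mu(Q_r(x,t))\geqslant\eta_0r^n .
\]
Otherwise Theorem \ref{thm:epsreg}, applied on $P_r(x,t+r^2/32)$, would make $u$ smooth near $(x,t)$.

Fix $0<t_0<T$ and let $r$ be small. A disjoint family of cylinders $Q_r$ centred on $\Sigma\cap\{t_0\leqslant t\leqslant T\}$ has at most $cT\mathcal E(u_0)r^{-n}$ members. If the centres lie in $\Sigma\cap\{t=T\}$, it has at most $c\,\mathcal E(u_0)r^{2-n}$ members. For a maximal family, the cylinders $Q_{3r}$ cover the set in question. Letting $r\to0$, and then $t_0\to0$, proves both estimates.
\end{proof}

The last proof follows the dichotomy of \cite{CD} and \cite[\S2.5]{FLMS}.

\begin{proof}[Proof of Theorem \ref{E}]
Since \eqref{eq:divform} is strongly parabolic, there is a maximal smooth solution, defined on $[0,T_{\max})$. Its energy is nonincreasing, so $\Psi(z,r)\leqslant r^{2-n}\mathcal E(u_0)$. Take $\eta_*\leqslant\eta_0r_0^{n-2}$.

Suppose first that $T_{\max}<\infty$, and let $r:=\min\{r_0,\frac12T_{\max}^{1/2}\}$. If $\mathcal E(u_0)\leqslant\eta_0r^{n-2}$, Theorem \ref{C} bounds all derivatives of $u$ as $t\to T_{\max}$, and the solution extends. Hence $\mathcal E(u_0)>\eta_0r^{n-2}$. This forces $r<r_0$ and gives the stated bound on $T_{\max}$.

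It remains to exclude $T_{\max}=\infty$. In that case Theorem \ref{C} gives $|\nabla u|\leqslant c$ at time $T:=r_0^2$. A uniformly Lipschitz map of small energy is uniformly close to a constant. So $u(\cdot,T)$ is null-homotopic if $\eta_*$ is small, which contradicts (i).

In case (ii), let $u_0=p$ outside $B_{r_0}(x_0)$. By Poincar\'e's inequality and the energy identity,
\[
\|u(\cdot,t)-p\|_{L^2(M)}^2\leqslant c\,\mathcal E(u_0)\qquad(0\leqslant t\leqslant T).
\]
Outside $\overline B_{r_0}(x_0)$, extend $u$ by the constant $p$ to negative times. The extension is a $0$-solution. Theorem \ref{thm:epsreg} therefore bounds $|\nabla u|$ in a fixed neighbourhood of $\partial B_{2r_0}(x_0)$, for all $t\in[0,T]$. For small $\eta_*$ we conclude that $|u-p|<1$ on
\[
\big(\partial B_{2r_0}(x_0)\times[0,T]\big)\cup\big(B_{2r_0}(x_0)\times\{T\}\big).
\]
Thus the restriction of $u$ to the boundary of $B_{2r_0}(x_0)\times[0,T]$ represents the same element of $\pi_n(\Sp^2)$ as $u_0$. It extends over the cylinder, so that element is zero, contradicting (ii).
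\end{proof}

\begin{example}[Singularities on every closed manifold]\label{ex:blowup}
The group $\pi_n(\Sp^2)$ is nonzero for every $n\geqslant2$ \cite{IMW}. Represent a nonzero element by a smooth map $\phi:\R^n\to\Sp^2$ which is constant outside the unit ball. In normal coordinates on $M$, set $u_0(x):=\phi(x/\rho)$, extended by that constant. Then $\mathcal E(u_0)\leqslant c_\phi\rho^{n-2}$. For small $\rho$, Theorem \ref{E} shows that the flow becomes singular by time $c_\phi\rho^2$.
\end{example}

\begin{remark}
Step 3 of Proposition \ref{prop:cacc} uses the symmetry of the target, and we make no claim for general target manifolds. The constants also depend on the damping $\lambda_1>0$, so nothing follows for Schr\"odinger maps.
\end{remark}

\end{document}
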